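\documentclass[11pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage{tikz-cd}
\usepackage[colorlinks]{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bP}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\fp}{\mathfrak p}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem*{thma}{Theorem A}
\newtheorem*{corb}{Corollary B}
\newtheorem{prop}[equation]{Proposition}
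\newtheorem{lem}[equation]{Lemma}
\newtheorem{question}[equation]{Question}
\theoremstyle{definition}
\newtheorem{dfn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[equation]{Remark}

\title{A rational fourfold with an irrational Fourier--Mukai partner}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper, we show that the derived category of a smooth complex projective variety does not determine whether the variety is rational. We construct smooth projective fourfolds $X$ and $Y$ with
\[
D(X)\simeq D(Y),
\]
where $Y$ is rational and $X$ is rationally connected but not stably rational. Both are relative compactified Jacobians of a net of genus two curves on the cubic scroll, and they are distinguished by the Artin--Mumford invariant. It follows that rationality, stable rationality, retract rationality and universal $\mathrm{CH}_0$-triviality all fail to be derived invariants in every dimension at least four. The kernel of the equivalence is the ideal sheaf of a relative theta divisor.
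\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $X$ be a smooth complex projective variety, and let $D(X)$ be its bounded derived category of coherent sheaves. This category determines the dimension and plurigenera of $X$ \cite{Orl03}, as well as its irregularity \cite{PS11}. By Castelnuovo's criterion, it therefore determines whether $X$ is rational when $\dim X\leq 2$.

Much work has gone into finding a criterion for rationality in terms of $D(X)$ in higher dimensions. Kuznetsov's conjecture on cubic fourfolds \cite{Kuz10} is the best known proposal, and the wider program is surveyed in \cite{Kuz16,AB17}. A necessary and sufficient criterion valid for all varieties can exist only if the following question has a positive answer.

\begin{question}\label{q:main}
Suppose $X$ and $Y$ are smooth complex projective varieties with $D(X)\simeq D(Y)$. If $Y$ is rational, must $X$ be rational, or at least stably rational?
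\end{question}

We answer both parts in the negative. Let $\Sigma\subset\bP^4$ be the smooth cubic scroll, with hyperplane class $H$. The curves in $|2H|$ have arithmetic genus two. Choose a general net $S\cong\bP^2$ in $|2H|$, with members $C_s$. Let $Y$ and $X$ be the moduli spaces of stable rank one torsion-free sheaves on the curves $C_s$ with Euler characteristic $1$ and $2$, respectively. For smooth $C_s$, their fibers over $s$ are $\Pic^2(C_s)$ and $\Pic^3(C_s)$. Let $\Theta\subset Y\times_S X$ be the closure of the set of pairs $(F,F(q))$, where $F$ is a line bundle of degree two on a smooth member $C_s$ and $q\in C_s$.

\begin{thma}
The moduli spaces $X$ and $Y$ are smooth projective fourfolds with the following properties.
\begin{enumerate}[(a)]
\item $Y$ is rational.
\item $X$ is rationally connected and $H^3(X,\Z)$ has an element of order two. In particular, $X$ is not stably rational.
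\item The ideal sheaf of $\Theta$ in $Y\times_S X$ is the kernel of an equivalence $D(Y)\simeq D(X)$.
\end{enumerate}
\end{thma}

\begin{corb}
For every $n\geq 4$, none of the following properties is a derived invariant of smooth projective rationally connected varieties of dimension $n$: rationality, stable rationality, retract rationality, universal $\mathrm{CH}_0$-triviality, and vanishing of the Brauer group.
\end{corb}

This leaves Question~\ref{q:main} undecided only in dimension three, which we do not treat.

The equivalence in Theorem~A is modeled on one found by Addington, Donovan and Meachan \cite{ADM16}, between the compactified Jacobians of degrees $0$ and $g-1$ of genus $g$ curves on a K3 surface; see also the earlier work of Sawon in genus two \cite{Saw08}. Addington, Antieau, Frei and Honigs \cite{AAFH21} used the equivalence between $\Pic^0$ and $\Pic^{g-1}$ to show that having a rational point is not a derived invariant. On the generic fiber over $S$, our equivalence is of this kind. What is new here is a family for which one total space is rational while the other carries a nonzero unramified Brauer class.

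Several other works supply ideas that we use. Arinkin \cite{Ari11,Ari13} proved autoduality for compactified Jacobians of integral curves with planar singularities, and Melo, Rapagnetta and Viviani \cite{MRV19} extended it to reduced curves. Our family has reducible members and no section, and we need an untwisted kernel over the whole base. We therefore give a direct proof, which combines a dimension argument of Bridgeland and Maciocia \cite{BM02} with arguments from \cite{Ari11,Ari13}. Our proof that the Brauer class is nonzero is a parity argument of the type used by Mestrano and Ramanan \cite{MR85}.

\subsection*{Outline of paper}
Section~\ref{sec:history} reviews earlier work on derived categories and rationality. Section~\ref{sec:curves} describes the curves in the net, and Section~\ref{sec:moduli} describes the moduli spaces and the theta divisor. Section~\ref{sec:FM} gives the criterion for equivalence that we will apply. Theorem~A and Corollary~B are proved in Section~\ref{sec:proof}. The local computation showing that the ideal of $\Theta$ is Cohen--Macaulay is in Appendix~\ref{app}.

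\subsection{Conventions and notation}
All schemes are over $\C$, and points are closed unless we say otherwise. The letter $\pi$ denotes the projection of either moduli space to $S$, and a subscript $s$ denotes a fiber. Points of $Y$ are usually written $F$, and points of $X$ are written $G$. From Section~\ref{sec:moduli} onward we use the cartesian square
\[
\begin{tikzcd}
W:=Y\times_S X \arrow[r]\arrow[d] & X\arrow[d,"\pi"]\\
Y\arrow[r,"\pi"] & S.
\end{tikzcd}
\]
The $\delta$-invariant of a reduced curve $C$ with normalization $\nu\colon\widetilde C\to C$ is the length of $\nu_*\cO_{\widetilde C}/\cO_C$. A curve is \emph{binodal} if it has exactly two singular points and both are nodes. We abbreviate maximal Cohen--Macaulay to MCM.

\section{Historical overview of derived categories and rationality}\label{sec:history}

The link between the two subjects comes from Orlov's blow-up formula \cite[Proposition~11.18]{Huy06}. Blowing up a smooth center adds copies of the derived category of the center. One can therefore hope that the part of $D(X)$ that does not come from codimension two or more is a birational invariant, and that it vanishes exactly when $X$ is rational. Kuznetsov's Griffiths component \cite{Kuz16} and the notion of categorical representability \cite{BB13,AB17} are two versions of this idea. Bernardara and Bolognesi \cite{BB13} obtained such a criterion for standard conic bundles over minimal rational surfaces.

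Question~\ref{q:main} has a positive answer for Fano varieties, since these are determined by their derived categories \cite{BO01}. It has been known since Mukai's work on abelian varieties \cite{Muk81} that derived equivalent varieties need not be birational. However, the standard examples have nonnegative Kodaira dimension, so neither partner is rational. The Hodge numbers cannot help in dimension four, where they are derived invariants \cite{Ant26}; see also \cite{Abu26}.

The invariant we use is that of Artin and Mumford \cite{AM72}. The Brauer group of a smooth projective variety is a stable birational invariant, and it equals the torsion subgroup of $H^3(X,\Z)$ when $H^2(X,\cO_X)=0$. Addington \cite{Add17} showed that the Brauer group is not a derived invariant, using a pair of Calabi--Yau threefolds. Theorem~A shows that this failure also occurs for rationally connected varieties, and that the partner with trivial Brauer group can be rational.

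\section{Genus two curves on the cubic scroll}\label{sec:curves}

The scroll $\Sigma$ is the blow-up of $\bP^2$ at a point, embedded by the conics through that point. Its anticanonical class is ample, $H^2=3$, and $K_\Sigma\cdot H=-5$. Put $L:=2H$. Then
\[
L^2=12,\qquad -K_\Sigma\cdot L=10,\qquad |L|\cong\bP^{11},
\]
and the members of $|L|$ have arithmetic genus two. Quadrics separate subschemes of length three in projective space, so $L$ is $2$-very ample. We use the following case of a result of Kool, Shende and Thomas.

\begin{prop}[{\cite[Proposition~2.1]{KST11}}]\label{KST}
In a general net of curves in a $2$-very ample linear system on a smooth projective surface, every member is reduced, finitely many members are binodal, and all other members have $\delta$-invariant at most one.
\end{prop}

Let $S\subset|L|$ be a general net, and let $\cC\subset S\times\Sigma$ be the universal curve. We write
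\[
U\subset S'\subset S
\]
for the open sets where $C_s$ is smooth and where $\delta(C_s)\leq1$, respectively. Thus $S\setminus S'$ is the finite set of binodal members.

\begin{lem}\label{net}
A general net has the following properties.
\begin{enumerate}[(a)]
\item Every reducible member is binodal and has the form $R\cup E$, where $R$ is a line with $-K_\Sigma\cdot R=2$ and $E$ is a smooth curve of genus one. In particular, for $s\in S'$ the curve $C_s$ is integral, of geometric genus at least one, and has at worst one node or one cusp.
\item At a binodal member, the smoothing parameters $t_1,t_2$ of the two nodes are formal coordinates on $S$.
\item $\cC$ is a smooth rational threefold, and every line bundle on $\cC_U$ has even degree on the fibers over $U$.
\item For $s\in U$, every monodromy invariant alternating form on $H_1(C_s,\Z)$ is an integer multiple of the intersection form.
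\end{enumerate}
\end{lem}

\begin{proof}
(a) Suppose $C_s=A+B$ with $A$ and $B$ nonzero and effective. Put $d=A\cdot H$, so that $1\leq d\leq5$. The Hodge index theorem gives $A^2\leq d^2/3$, and hence
\[
2\geq\delta(C_s)\geq A\cdot B=2d-A^2\geq \frac{d(6-d)}{3}.
\]
It follows that $A\cdot B=\delta(C_s)=2$ and $d\in\{1,5\}$. We may assume $d=1$. Then $A$ is a line with $A^2=0$, so $-K_\Sigma\cdot A=2$. The two nodes of $C_s$ are the points of $A\cap B$, so $B$ is smooth. It is connected, since otherwise one of its components would meet the rest of $C_s$ at most once, against the inequality above. The genus formula now shows that $B$ has genus one.

(b) If the nodes are $p_1,p_2$, the differential of $(t_1,t_2)$ on $|L|$ is given by evaluating sections of $L$ at $p_1$ and $p_2$. This is surjective because $L$ is very ample. So the binodal locus is smooth of codimension two, with local equations $t_1=t_2=0$, and a general plane meets it transversally.

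(c) The net has no base points, so $\cC\to\Sigma$ is a $\bP^1$-bundle. Its Picard group is generated by $\Pic(\Sigma)$ and $\cO_S(1)$, and it surjects onto $\Pic(\cC_U)$. The bundle $\cO_S(1)$ has degree zero on $C_s$, and a class $A\in\Pic(\Sigma)$ has degree $2A\cdot H$.

(d) The net contains a Lefschetz pencil. Since $H^1(\Sigma,\C)=0$, all of $H^1(C_s,\C)$ is vanishing cohomology, so the monodromy representation on it is irreducible \cite[\S5]{Del74}. By Schur's lemma the space of invariant bilinear forms has dimension one. The intersection form is unimodular, so it generates the integral ones.
\end{proof}

\section{The moduli spaces $X$ and $Y$}\label{sec:moduli}

We first show that $X$ and $Y$ are smooth and describe their fibers over $S$. We then study the family of sheaves on $X$ defined by the theta divisor.

\subsection{Structure of $X$ and $Y$}
Let $M_k$ be the projective moduli space of pure one-dimensional sheaves on $\Sigma$ with $c_1=L$ and $\chi=k$ that are semistable with respect to $-K_\Sigma$ \cite[Chapter~4]{HL10}. The Fitting support defines a morphism $M_k\to|L|$.

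\begin{dfn}
We set $Y:=M_1\times_{|L|}S$ and $X:=M_2\times_{|L|}S$.
\end{dfn}

Since $C_s$ is reduced, a family of pure sheaves with Fitting support $C_s$ is the same as a family of torsion-free sheaves on $C_s$ that have rank one on each component.

Every sheaf parametrized by $X$ or $Y$ is stable. This is clear on an integral curve. On $R\cup E$, a proper nonzero subsheaf of the same slope would be supported on $R$ or on $E$. Its Euler characteristic would be $k/5$ or $4k/5$, and neither is an integer for $k=1,2$.

The fibers $X_s$ and $Y_s$ are therefore fine compactified Jacobians of a reduced curve with planar singularities. Such a scheme is connected and reduced, it has pure dimension equal to the arithmetic genus, and the line bundles form a dense open subset \cite{AIK77}, \cite[Theorem~A]{MRV17}. In particular, $X_s$ and $Y_s$ are integral surfaces when $C_s$ is integral.

\begin{prop}\label{smooth}
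For a general net, $X$ and $Y$ are smooth connected projective fourfolds, flat over $S$, and $\omega_X$ is the pullback of a line bundle on $S$. The scheme $W$ is a normal Cohen--Macaulay variety of dimension six.
\end{prop}

\begin{proof}
If $F$ is stable, then $F\otimes\omega_\Sigma$ is stable of smaller slope, so
\[
\Ext^2_\Sigma(F,F)=\Hom(F,F\otimes\omega_\Sigma)^\vee=0.
\]
Hence the stable locus of $M_k$ is smooth of dimension $L^2+1=13$. By Kleiman's transversality theorem \cite{Kle74}, the preimage in it of a general plane in $\bP^{11}$ is smooth of dimension four. The fibers over $S$ have dimension two, which gives flatness, and they are connected, which gives connectedness.

The bundle $\omega_X$ is trivial on the generic fiber, a torsor under an abelian surface. It is thus represented by a sum of prime divisors lying over curves in $S$. Only finitely many fibers fail to be integral, so each such divisor is the full pullback of its image.

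Finally, $W$ is cut out locally by two equations in $Y\times X$, so it is Cohen--Macaulay. It is flat over $S$ with reduced fibers and with smooth connected general fiber. Hence it is irreducible and regular in codimension one.
\end{proof}

We fix from now on a net for which Lemma~\ref{net} and Proposition~\ref{smooth} hold.

\subsection{Structure of the theta divisor}
Over $U$, the locus $\Theta$ is the image of the embedding $Y_U\times_U\cC_U\to W$, $(F,q)\mapsto(F,F(q))$. Its closure, with the reduced structure, is thus a prime divisor on $W$. Let $\cP\subset\cO_W$ be its ideal sheaf, which is reflexive of rank one. For $F\in Y_s$ we write $P_F$ for the restriction of $\cP$ to $\{F\}\times X_s$, viewed as a sheaf on $X$ when convenient.

\begin{prop}\label{MCM}
The sheaf $\cP$ is MCM on $W$. Over $S'$, the points of $\Theta$ are exactly the pairs $(F,G)$ with $\Hom(F,G)\neq0$.
\end{prop}

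This is proved in Appendix~\ref{app}. Since $Y$ is smooth and the fibers of $W\to Y$ have pure dimension two, it implies that $\cP$ is flat over $Y$ and that each $P_F$ is MCM on $X_s$.

When $F$ is a line bundle we can describe $P_F$ explicitly. For fixed $s$ there is a universal sheaf $\cG$ on $X_s\times C_s$, obtained by rigidifying at a smooth point of $C_s$. For a smooth point $x\in C_s$, let $\cG_x$ be the line bundle $\cG|_{X_s\times\{x\}}$.

\begin{lem}\label{formula}
Let $F,F'\in Y_s$ be line bundles. Write $F'\cong F(-\sum n_ix_i)$, where the $x_i$ are smooth points of $C_s$ and $\sum n_i=0$. Then $P_F$ and $P_{F'}$ are line bundles on $X_s$, and
\begin{equation}\label{eq:N}
P_{F'}\otimes P_F^{-1}\cong\bigotimes_i\cG_{x_i}^{\otimes n_i}.
\end{equation}
\end{lem}

\begin{proof}
Let $W^\circ\subset W$ be the open set where $F$ is a line bundle. There $\chi(F^{-1}\otimes G)=0$, so the determinant of $R\Gamma(F^{-1}\otimes G)$ defines an effective Cartier divisor on $W^\circ$, supported where $\Hom(F,G)\neq0$. It can be constructed \'etale locally, since it does not depend on the choice of universal sheaves.

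By Proposition~\ref{MCM} this divisor has the same support as $\Theta$ over $S'$, that is, outside codimension two. It has multiplicity one, because on the Jacobian of a smooth curve it is Riemann's theta divisor. So it equals $\Theta\cap W^\circ$, and
\[
P_F\cong\det R\Gamma(C_s,F^{-1}\otimes\cG).
\]
Replacing $F^{-1}$ by $F^{-1}(x)$ tensors the right side by $\cG_x$, which gives \eqref{eq:N}.
\end{proof}

\begin{lem}\label{hom}
For $s\in S$, let $T_s$ be the set of pairs $(F,F')\in Y_s\times Y_s$ with $F\not\cong F'$ and $\Hom(P_F,P_{F'})\neq0$.
\begin{enumerate}[(a)]
\item If $C_s$ is integral, then $\dim T_s\leq2$. If $C_s$ is smooth, then $T_s$ is empty.
\item If $C_s$ is reducible, then $\dim T_s\leq3$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The sheaves $P_F$ are torsion-free on the integral surface $X_s$. By flatness they all have the same Hilbert polynomial, and in particular they have rank one. A nonzero map between two of them is therefore an isomorphism.

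Suppose first that $F$ and $F'$ are line bundles. Choose a line bundle $A$ of degree four on $C_s$, and consider the Abel map $C_s\to X_s$, $q\mapsto I_q\otimes A$. It pulls \eqref{eq:N} back to $\cO(-\sum n_ix_i)\cong F'\otimes F^{-1}$. So $P_F\cong P_{F'}$ implies $F\cong F'$. This settles the smooth case.

In general, let $B\subset Y_s$ be the complement of the set of line bundles, so $\dim B\leq1$. We have just seen that $T_s$ contains no pair of line bundles, and that each point of $B$ is paired with at most one line bundle. All other pairs lie in $B\times B$, so $\dim T_s\leq2$.

(b) We adapt an argument from \cite{Ari11}. Write $C_s=R\cup E$, with nodes $p_1,p_2$. Let $J$ be the connected commutative group of line bundles of degree zero on both components. It acts on $X_s$ and $Y_s$ by tensor product.

Let $F,F'$ be line bundles, put $N=P_{F'}\otimes P_F^{-1}$, and suppose $H^0(X_s,N)\neq0$. By \eqref{eq:N} and the equality $\sum n_i=0$, the pullback of $N$ under the action map $J\times X_s\to X_s$ is the external product of a line bundle on $J$ with $N$. Since $H^0(\cO_{X_s})=\C$, this gives an action of $J$ on the projective space of $H^0(X_s,N)$. By Borel's fixed point theorem, some nonzero section has a $J$-invariant zero set. This section is nonzero at some line bundle $G_0$, so $N$ is trivial on the orbit $J\cdot G_0$.

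Put $E^\circ=E\setminus\{p_1,p_2\}$ and fix $q_0\in E^\circ$. The map $E^\circ\to J\cdot G_0$, $q\mapsto G_0(q_0-q)$, pulls $N$ back to $(F'\otimes F^{-1})|_{E^\circ}$, again by \eqref{eq:N}. It follows that
\[
(F'\otimes F^{-1})|_E\cong\cO_E(m_1p_1+m_2p_2)\qquad\text{for some }m_1,m_2\in\Z.
\]
There are only countably many such bundles, whereas $J\to\Pic^0(E)$ is surjective. Hence the closed set where $\Hom(P_F,P_{F'})\neq0$ contains no irreducible component of $Y_s\times Y_s$.
\end{proof}

\section{Fourier--Mukai functors with flat kernels}\label{sec:FM}

\subsection{A criterion for equivalence}
In this subsection only, $X$ and $Y$ are arbitrary smooth projective varieties of the same dimension $n\geq2$, and $\cP$ is a nonzero coherent sheaf on $Y\times X$, flat over $Y$. Let $\Phi\colon D(Y)\to D(X)$ be the functor with kernel $\cP$, so that $\Phi(\cO_y)=P_y$.

\begin{thm}[Bondal--Orlov, Bridgeland; see {\cite[Propositions~7.1 and~7.11]{Huy06}}]\label{BOB}
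Suppose that $\Hom(P_y,P_y)=\C$ and $P_y\otimes\omega_X\cong P_y$ for all $y$, and that $\Ext^*(P_y,P_{y'})=0$ for all $y\neq y'$. Then $\Phi$ is an equivalence.
\end{thm}

We will not check these conditions at every point. The following standard fact lets us replace them by dimension estimates.

\begin{lem}\label{acyclic}
Let $\cK$ be a complex of vector bundles in degrees $[a,b]$ on a smooth variety, exact outside a closed set $Z$ of codimension $c$. Then $\cH^i(\cK)=0$ for $i<a+c$. In particular, $c\leq b-a$ unless $\cK$ is exact.
\end{lem}

\begin{proof}
The complex $\cK$ is quasi-isomorphic to its local cohomology along $Z$. The local cohomology sheaves of a vector bundle along $Z$ vanish in degrees less than $c$.
\end{proof}

The next statement is a variant of the criterion of Bridgeland and Maciocia \cite{BM02}. The last step of its proof is as in \cite{Ari13}.

\begin{prop}\label{criterion}
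Suppose that $P_y\otimes\omega_X\cong P_y$ for all $y$, and that the following hold.
\begin{enumerate}[(i)]
\item The set $Z$ of pairs $y\neq y'$ with $\Ext^*(P_y,P_{y'})\neq0$ has dimension at most $n+1$.
\item The set $T$ of pairs $y\neq y'$ with $\Hom(P_y,P_{y'})\neq0$ has dimension at most $n-1$.
\item For general $y$ we have $\Hom(P_y,P_y)=\C$, and for every length two subscheme $v\subset Y$ supported at $y$ the extension $0\to P_y\to\Phi(\cO_v)\to P_y\to0$ does not split.
\end{enumerate}
Then $\Phi$ is an equivalence.
\end{prop}

\begin{proof}
Consider the perfect complex
\[
\cK:=Rp_{12*}R\mathcal{H}om(p_{13}^*\cP,p_{23}^*\cP)
\]
on $Y\times Y$. Its derived fiber at $(y,y')$ is $R\Hom_X(P_y,P_{y'})$. So $\cK$ is locally a complex of vector bundles in degrees $[0,n]$, and its support is the union of $Z$ and the diagonal $\Delta$.

Suppose $Z$ is nonempty, and let $Z'$ be an irreducible component of $Z$, of codimension $c$ in $Y\times Y$. By (i) we have $c\geq n-1$. Lemma~\ref{acyclic}, applied near a general point of $Z'$, gives $c\leq n$, that is, $\dim Z'\geq n$. By (ii), a general point $(y,y')$ of $Z'$ then satisfies
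\[
\Hom(P_y,P_{y'})=0,\qquad \Ext^n(P_y,P_{y'})\cong\Hom(P_{y'},P_y)^\vee=0.
\]
Near this point $\cK$ is a complex of vector bundles in degrees $[1,n-1]$. The lemma now gives $c\leq n-2$, a contradiction. Thus $Z$ is empty.

By the lemma once more, $\cK\cong\cM[-n]$ for a sheaf $\cM$ with support $\Delta$. It has projective dimension at most $n$, so it is Cohen--Macaulay. Since $\cM$ is the top cohomology sheaf of $\cK$, for any finite subscheme $v\subset Y$ we have
\[
H^0(\cM|_{\{y\}\times v})\cong\Ext^n(P_y,\Phi(\cO_v))\cong\Hom(\Phi(\cO_v),P_y)^\vee.
\]
Let $y$ be general. By (iii) this space has dimension one whenever $v$ is supported at $y$ and has length one or two. So $\cM|_{\{y\}\times Y}$ is the structure sheaf of a subscheme supported at $y$ with no nonzero tangent vector; that is, it is $\cO_y$.

It follows that $\cM$ has length one at the generic point of $\Delta$. Having no embedded points, it is annihilated by the ideal of $\Delta$. It is then an MCM sheaf of rank one on the smooth variety $\Delta$, hence a line bundle. The Koszul resolution gives $\Hom(P_y,P_y)\cong\mathrm{Tor}_n(\cM,\cO_{(y,y)})\cong\C$ for every $y$, and Theorem~\ref{BOB} applies.
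\end{proof}

\subsection{Strategy for the proof of Theorem A}
We return to the moduli spaces of Section~\ref{sec:moduli}. Three features of the net drive the proof. First, its dimension equals the genus, which makes $Y$ birational to $\Sym^2\Sigma$. Second, the class $L$ is divisible by two, which prevents $X$ from carrying a universal sheaf. Third, the net contains no sum of two hyperplane sections, so $X$ has no strictly semistable points, and the obstruction to a universal sheaf is a Brauer class on all of $X$.

After proving the first two assertions we apply Proposition~\ref{criterion} to the ideal of $\Theta$. We prove that $X$ is rationally connected last, since the argument uses the equivalence.

\section{Proof of Theorem A}\label{sec:proof}

\subsection{Rationality of $Y$}
A general line bundle of degree two on a smooth curve of genus two has a unique effective divisor. So $Y$ is birational to the relative symmetric square of $\cC_U$ over $U$.

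The net defines a finite surjective morphism $\Sigma\to S^\vee$, under which its members are the preimages of lines. Two general points of $\Sigma$ thus lie on a unique member, and that member is smooth. Hence the relative symmetric square maps birationally onto $\Sym^2\Sigma$. Symmetric powers of rational varieties are rational \cite{Mat68}, and this proves part (a).

\subsection{The Brauer group of $X$}
The moduli stack of the sheaves parametrized by $X$ is a $\mathbb G_m$-gerbe over $X$. Its class $\alpha\in\Br(X)$ vanishes if and only if there is a universal sheaf on $X\times_S\cC$.

\begin{prop}\label{brauer}
The class $\alpha$ has order two.
\end{prop}

\begin{proof}
The derived pushforward to $X$ of the $\alpha$-twisted universal sheaf is a twisted perfect complex of rank $\chi(G)=2$. Its determinant shows that $2\alpha=0$.

Suppose that $\alpha=0$, and let $\cG$ be a universal sheaf. Its restriction to $X_U\times_U\cC_U$ is a line bundle. Consider the Abel map
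\[
a\colon\cC_U\to X_U,\qquad q\in C_s\longmapsto\omega_{C_s}(q).
\]
It identifies the local systems $H_1(C_s,\Z)$ and $H_1(X_s,\Z)$. So $H^2(X_s,\Z)$ is the group of alternating forms on $H_1(C_s,\Z)$, and the theta class $\theta$ corresponds to the intersection form.

The class $\xi_s=c_1(\cG|_{X_s\times\{x\}})\in H^2(X_s,\Z)$ does not depend on $x\in C_s$. The classes $\xi_s$ therefore form a section of $R^2\pi_*\Z$ over $U$. By Lemma~\ref{net}(d), $\xi_s=m\theta$ for some integer $m$. Since $a^*\theta$ has degree two, $a^*\xi_s$ has degree $2m$.

On the other hand, the seesaw theorem gives a line bundle $N$ on $\cC_U$ such that
\[
(a\times\mathrm{id})^*\cG\cong\cO(\Delta)\otimes p_2^*\omega_{\cC_U/U}\otimes p_1^*N
\]
on $\cC_U\times_U\cC_U$. Taking degrees on $C_s\times\{x\}$, we find
\[
2m=1+\deg(N|_{C_s}).
\]
So $N$ has odd degree on the fibers, which contradicts Lemma~\ref{net}(c).
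\end{proof}

This already shows that $X$ is not stably rational.

\subsection{The equivalence}
We regard $\cP$ as a sheaf on $Y\times X$ and verify the hypotheses of Proposition~\ref{criterion} with $n=4$. It is flat over $Y$ by Proposition~\ref{MCM}. Each $P_F$ is a sheaf on a fiber of $\pi$, so $P_F\otimes\omega_X\cong P_F$ by Proposition~\ref{smooth}. Sheaves on different fibers are orthogonal, so the sets $Z$ and $T$ lie in $Y\times_SY$.

\emph{Condition (i).} Let $s\in U$, and let $F,F'\in Y_s$ be distinct. By Lemma~\ref{hom}(a), the algebraically trivial line bundle $N=P_{F'}\otimes P_F^{-1}$ on the abelian surface $X_s$ is nontrivial, so it has no cohomology. The normal bundle of $X_s$ is trivial, and the spectral sequence
\[
H^p(X_s,N)\otimes\textstyle\bigwedge^qT_sS\ \Longrightarrow\ \Ext_X^{p+q}(P_F,P_{F'})
\]
shows that $(F,F')\notin Z$. Hence $Z$ lies over the curve $S\setminus U$, and $\dim Z\leq1+4=5$.

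\emph{Condition (ii).} By Lemma~\ref{hom}, the set $T$ lies over $S\setminus U$. Its fibers have dimension at most two, apart from finitely many of dimension at most three. So $\dim T\leq3$.

\emph{Condition (iii).} Let $s\in U$ and $F\in Y_s$. Then $P_F$ is a line bundle on $X_s$, so it is simple. Let $v\subset Y$ be a length two subscheme supported at $F$. If $v\not\subset Y_s$, some local function on $S$ vanishing at $s$ acts nontrivially on $\cO_v$, and by flatness also on $\Phi(\cO_v)$. It acts by zero on $P_F\oplus P_F$, so the extension does not split. If $v\subset Y_s$, the class of the extension in $H^1(\cO_{X_s})$ is the derivative along $v$ of the map $Y_s\to\Pic(X_s)$, $F\mapsto P_F$. This map is an isomorphism onto a connected component, because $\theta$ is a principal polarization. So the class is nonzero.

Thus $\Phi\colon D(Y)\to D(X)$ is an equivalence, which proves part (c).

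\subsection{Rational connectedness of $X$}
We begin with a trace argument, as in \cite{Abu17}. The complex $\cE=\Phi(\cO_Y)$ has rank one, since the dual of a principal polarization on an abelian surface has Euler characteristic one. The trace makes $\cO_X$ a direct summand of $R\mathcal{H}om(\cE,\cE)$. Therefore $H^*(X,\cO_X)$ is a summand of
\[
\Ext^*_X(\cE,\cE)\cong H^*(Y,\cO_Y)=\C,
\]
and $H^i(X,\cO_X)=0$ for $i>0$. In particular $\Br(X)$ is the torsion subgroup of $H^3(X,\Z)$, which has an element of order two by Proposition~\ref{brauer}. Also $H^0(X,\omega_X)=0$. Since $\omega_X$ is pulled back from $\bP^2$, it follows that $-K_X$ is nef.

Next, $X$ is simply connected. The fibers of $\pi$ are connected and reduced and $S$ is simply connected, so $\pi_1(X_s)\to\pi_1(X)$ is surjective for general $s$ \cite[Lemma~1.5]{Nor83}. The Abel map induces a surjection $\pi_1(C_s)\to\pi_1(X_s)$. It extends to a morphism $\cC^\circ\to X$, where $\cC^\circ\subset\cC$ is open with complement of codimension at least two. By Lemma~\ref{net}(c), $\cC^\circ$ is simply connected. The surjection $\pi_1(C_s)\to\pi_1(X)$ factors through $\pi_1(\cC^\circ)$, so $\pi_1(X)$ is trivial.

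Cao and H\"oring \cite{CH19} proved that a simply connected projective manifold with nef anticanonical class is the product of a rationally connected manifold and a manifold with trivial canonical bundle. As $X$ has no nonzero holomorphic forms of positive degree, the second factor is a point. This proves part (b) and completes the proof of Theorem~A. \qed

\subsection{Proof of Corollary B}
The varieties $Y\times\bP^{n-4}$ and $X\times\bP^{n-4}$ are rationally connected. They are derived equivalent by the external product of $\cP$ with the structure sheaf of the diagonal of $\bP^{n-4}$. Each of the five properties in the statement implies the next; for the last two implications see \cite{CTP16,ACTP17}. The first variety is rational, so it has all five. The second has Brauer group $\Br(X)\neq0$, so it has none. \qed

\appendix
\section{Computing the depth of the ideal of $\Theta$}\label{app}

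Here we prove Proposition~\ref{MCM}. Over $S'$ we identify $\Theta$ with a Quot scheme that is a local complete intersection. Over the remaining points of $S$ we use the local product structure of $W$ to reduce to the first case.

\subsection{Members with $\delta\leq1$}\label{app:first}
The assertions are \'etale local on $X$. Let $V\to X_{S'}$ be an \'etale morphism for which there is a universal sheaf $\cG$ on $V\times\Sigma$. Let $Q=\bP(\cG)$ be the scheme of length one quotients of the sheaves in this family.

A pure one-dimensional sheaf on a smooth surface has projective dimension one. After shrinking $V$, we therefore have a resolution
\[
0\to\cE_1\to\cE_0\to\cG\to0
\]
by vector bundles of the same rank $r$. So $Q$ is locally defined by $r$ equations in the smooth scheme $\bP(\cE_0)$, which has dimension $r+5$. A rank one torsion-free module over a node or a cusp is generated by at most two elements, so the fibers of $Q\to V$ have dimension one. It follows that $Q$ is a local complete intersection of pure dimension five, and that each of its components dominates a component of $V$. Over $U$ we have $Q=V\times_S\cC$, which is smooth. Hence $Q$ is reduced.

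The kernel of a length one quotient of $G$ is a rank one torsion-free sheaf with $\chi=1$ on an integral curve. Taking kernels thus gives a proper morphism
\[
j\colon Q\to Y\times_SV.
\]
Every nonzero map $F\to G$ is injective with cokernel of length one. So the scheme-theoretic fiber of $j$ over $(F,G)$ is the projective space of lines in $\Hom(F,G)$, as for the Abel maps of \cite{AK80}.

We claim that $\dim\Hom(F,G)\leq1$. If $\varphi$ and $\psi$ were independent, then $\psi/\varphi$ would be a nonconstant rational function on $C_s$. Its degree is at least two, since the normalization has positive genus by Lemma~\ref{net}(a). For general $\lambda\in\C$, the map $\psi-\lambda\varphi$ would then vanish at two or more smooth points. This is impossible, as its cokernel has length one.

The nonempty fibers of $j$ are thus reduced points, so $j$ is a closed immersion. Since $Q$ is reduced and its part over $U$ is dense, $j$ identifies $Q$ with $\Theta\times_XV$. This proves the second assertion of Proposition~\ref{MCM}, and shows that $\Theta$ is Cohen--Macaulay over $S'$. The depth lemma, applied to
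\[
0\to\cP\to\cO_W\to\cO_\Theta\to0,
\]
now shows that $\cP$ is MCM over $S'$.

\subsection{Binodal members}
Let $C_s$ have nodes $p_1,p_2$. By Lemma~\ref{net}(b), $\widehat\cO_{S,s}=\C[[t_1,t_2]]$. We use the standard description of deformations of sheaves on nodal curves \cite[\S3]{CKV15}. If $F\in Y_s$ fails to be locally free exactly at the nodes $p_i$ with $i\in I$, then $\widehat\cO_{Y,F}$ is a power series ring over
\[
\widehat\cO_{S,s}[[\,u_i,v_i : i\in I\,]]\big/(u_iv_i-t_i : i\in I).
\]
The same holds for $G\in X_s$. Consequently $B:=\widehat\cO_{W,(F,G)}$ is the completion at the origin of $A_1\otimes_\C A_2\otimes_\C A_0$, where $A_0$ is a polynomial ring and, for $i=1,2$, the $\C[t_i]$-algebra $A_i$ is given by the following table.

\begin{center}
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{c|c|c}
Sheaves that are free at $p_i$ & $A_i$ & $t_i$\\\hline
both $F$ and $G$ & $\C[t_i]$ & $t_i$\\
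exactly one of them & $\C[u_i,v_i]$ & $u_iv_i$\\
neither & $\C[u_i,v_i,u_i',v_i']/(u_iv_i-u_i'v_i')$ & $u_iv_i$
\end{tabular}
\end{center}

\begin{lem}\label{classgroup}
Every reflexive $B$-module of rank one is the completion of $N_1\otimes N_2\otimes A_0$, for some graded reflexive $A_i$-modules $N_i$ of rank one.
\end{lem}

\begin{proof}
Suppose $k$ of the two rings $A_i$ are singular. Each singular one is a threefold node, and has a small resolution by the total space of $\cO_{\bP^1}(-1)^{\oplus2}$. Let $\widetilde W\to\Spec B$ be the base change of the product of these resolutions. The scheme $\widetilde W$ is regular and the morphism is small, so $\Cl(B)=\Pic(\widetilde W)$.

The closed fiber is $(\bP^1)^k$. Its conormal bundle is a sum of trivial line bundles and pullbacks of $\cO_{\bP^1}(1)$, so none of its symmetric powers has first cohomology. By the theorem on formal functions, $\Pic(\widetilde W)\to\Pic((\bP^1)^k)$ is injective. Every line bundle on $\widetilde W$ is therefore pulled back from an external product of line bundles on the small resolutions. Pushing forward and using the K\"unneth formula and flat base change gives the result.
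\end{proof}

Apply the lemma to the completion $\widehat\cP$ of $\cP$ at $(F,G)$. It suffices to show that $N_1$ and $N_2$ are MCM, since a tensor product over $\C$ of MCM modules is MCM. By symmetry we consider only $N_1$.

Let $\fp\subset B$ be the prime ideal generated by the homogeneous maximal ideal $\mathfrak m$ of $A_1$. It meets $A_2$ only in zero. In particular $t_2\notin\fp$, so $\fp$ lies over a nonclosed point of $S$, which belongs to $S'$. The completion map has regular fibers, so Section~\ref{app:first} shows that $\widehat\cP_\fp$ is MCM. Moreover $N_2$ becomes free of rank one after localizing at $\fp$, and hence
\[
\widehat\cP_\fp\cong N_1\otimes_{A_1}B_\fp.
\]
The map $(A_1)_{\mathfrak m}\to B_\fp$ is flat and local, and its closed fiber is a field. So it preserves depth and dimension, and $N_1$ is MCM. This completes the proof of Proposition~\ref{MCM}. \qed

\begin{thebibliography}{AAFH21}

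\bibitem[Abu17]{Abu17} R.~Abuaf, \emph{Homological units}, Int. Math. Res. Not. IMRN (2017), no.~22, 6943--6960.

\bibitem[Abu26]{Abu26} R.~Abuaf, \emph{Hirzebruch signature theorem on Hochschild homology, with applications to derived invariance of Hodge numbers}, arXiv:2609.08917.

\bibitem[Add17]{Add17} N.~Addington, \emph{The Brauer group is not a derived invariant}, Brauer groups and obstruction problems, Progr. Math. 320, Birkh\"auser, 2017, 1--5.

\bibitem[AAFH21]{AAFH21} N.~Addington, B.~Antieau, S.~Frei, and K.~Honigs, \emph{Rational points and derived equivalence}, Compos. Math. 157 (2021), 1036--1050.

\bibitem[ADM16]{ADM16} N.~Addington, W.~Donovan, and C.~Meachan, \emph{Moduli spaces of torsion sheaves on K3 surfaces and derived equivalences}, J. Lond. Math. Soc. (2) 93 (2016), 846--865.

\bibitem[AIK77]{AIK77} A.~Altman, A.~Iarrobino, and S.~Kleiman, \emph{Irreducibility of the compactified Jacobian}, Real and complex singularities (Oslo, 1976), Sijthoff and Noordhoff, 1977, 1--12.

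\bibitem[AK80]{AK80} A.~Altman and S.~Kleiman, \emph{Compactifying the Picard scheme}, Adv. Math. 35 (1980), 50--112.

\bibitem[Ant26]{Ant26} B.~Antieau, \emph{Hodge numbers are derived invariants for complex fourfolds}, 2026, \url{https://antieau.github.io/2026/07/31/hodge-fourfolds.html}.

\bibitem[Ari11]{Ari11} D.~Arinkin, \emph{Cohomology of line bundles on compactified Jacobians}, Math. Res. Lett. 18 (2011), 1215--1226.

\bibitem[Ari13]{Ari13} D.~Arinkin, \emph{Autoduality of compactified Jacobians for curves with plane singularities}, J. Algebraic Geom. 22 (2013), 363--388.

\bibitem[AM72]{AM72} M.~Artin and D.~Mumford, \emph{Some elementary examples of unirational varieties which are not rational}, Proc. London Math. Soc. (3) 25 (1972), 75--95.

\bibitem[AB17]{AB17} A.~Auel and M.~Bernardara, \emph{Cycles, derived categories, and rationality}, Surveys on recent developments in algebraic geometry, Proc. Sympos. Pure Math. 95, Amer. Math. Soc., 2017, 199--266.

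\bibitem[ACTP17]{ACTP17} A.~Auel, J.-L.~Colliot-Th\'el\`ene, and R.~Parimala, \emph{Universal unramified cohomology of cubic fourfolds containing a plane}, Brauer groups and obstruction problems, Progr. Math. 320, Birkh\"auser, 2017, 29--55.

\bibitem[BB13]{BB13} M.~Bernardara and M.~Bolognesi, \emph{Derived categories and rationality of conic bundles}, Compos. Math. 149 (2013), 1789--1817.

\bibitem[BO01]{BO01} A.~Bondal and D.~Orlov, \emph{Reconstruction of a variety from the derived category and groups of autoequivalences}, Compositio Math. 125 (2001), 327--344.

\bibitem[BM02]{BM02} T.~Bridgeland and A.~Maciocia, \emph{Fourier--Mukai transforms for K3 and elliptic fibrations}, J. Algebraic Geom. 11 (2002), 629--657.

\bibitem[CH19]{CH19} J.~Cao and A.~H\"oring, \emph{A decomposition theorem for projective manifolds with nef anticanonical bundle}, J. Algebraic Geom. 28 (2019), 567--597.

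\bibitem[CKV15]{CKV15} S.~Casalaina-Martin, J.~L.~Kass, and F.~Viviani, \emph{The local structure of compactified Jacobians}, Proc. Lond. Math. Soc. (3) 110 (2015), 510--542.

\bibitem[CTP16]{CTP16} J.-L.~Colliot-Th\'el\`ene and A.~Pirutka, \emph{Hypersurfaces quartiques de dimension 3: non-rationalit\'e stable}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) 49 (2016), 371--397.

\bibitem[Del74]{Del74} P.~Deligne, \emph{La conjecture de Weil. I}, Publ. Math. IH\'ES 43 (1974), 273--307.

\bibitem[Huy06]{Huy06} D.~Huybrechts, \emph{Fourier--Mukai transforms in algebraic geometry}, Oxford University Press, 2006.

\bibitem[HL10]{HL10} D.~Huybrechts and M.~Lehn, \emph{The geometry of moduli spaces of sheaves}, second ed., Cambridge University Press, 2010.

\bibitem[Kle74]{Kle74} S.~Kleiman, \emph{The transversality of a general translate}, Compositio Math. 28 (1974), 287--297.

\bibitem[KST11]{KST11} M.~Kool, V.~Shende, and R.~P.~Thomas, \emph{A short proof of the G\"ottsche conjecture}, Geom. Topol. 15 (2011), 397--406.

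\bibitem[Kuz10]{Kuz10} A.~Kuznetsov, \emph{Derived categories of cubic fourfolds}, Cohomological and geometric approaches to rationality problems, Progr. Math. 282, Birkh\"auser, 2010, 219--243.

\bibitem[Kuz16]{Kuz16} A.~Kuznetsov, \emph{Derived categories view on rationality problems}, Rationality problems in algebraic geometry, Lecture Notes in Math. 2172, Springer, 2016, 67--104.

\bibitem[Mat68]{Mat68} A.~Mattuck, \emph{The field of multisymmetric functions}, Proc. Amer. Math. Soc. 19 (1968), 764--765.

\bibitem[MRV17]{MRV17} M.~Melo, A.~Rapagnetta, and F.~Viviani, \emph{Fine compactified Jacobians of reduced curves}, Trans. Amer. Math. Soc. 369 (2017), 5341--5402.

\bibitem[MRV19]{MRV19} M.~Melo, A.~Rapagnetta, and F.~Viviani, \emph{Fourier--Mukai and autoduality for compactified Jacobians, II}, Geom. Topol. 23 (2019), 2335--2395.

\bibitem[MR85]{MR85} N.~Mestrano and S.~Ramanan, \emph{Poincar\'e bundles for families of curves}, J. Reine Angew. Math. 362 (1985), 169--178.

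\bibitem[Muk81]{Muk81} S.~Mukai, \emph{Duality between $D(X)$ and $D(\hat X)$ with its application to Picard sheaves}, Nagoya Math. J. 81 (1981), 153--175.

\bibitem[Nor83]{Nor83} M.~V.~Nori, \emph{Zariski's conjecture and related problems}, Ann. Sci. \'Ecole Norm. Sup. (4) 16 (1983), 305--344.

\bibitem[Orl03]{Orl03} D.~Orlov, \emph{Derived categories of coherent sheaves and equivalences between them}, Russian Math. Surveys 58 (2003), 511--591.

\bibitem[PS11]{PS11} M.~Popa and C.~Schnell, \emph{Derived invariance of the number of holomorphic 1-forms and vector fields}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) 44 (2011), 527--536.

\end{thebibliography}

\end{document}
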